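\documentclass[11pt]{amsart}

\usepackage{amsfonts,amsmath,amsthm}
\usepackage[english]{babel}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{remark}[thm]{Remark}

\numberwithin{equation}{section}

\def \RR {\mathbb{R}}
\def \CC {\mathbb{C}}
\def \ZZ {\mathbb{Z}}
\def \HH {\mathbb{H}}
\def \BB {\mathbb{B}}
\def \s {\mathbb{S}}
\def \cC {\mathcal{C}}
\def \cE {\mathcal{E}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[On point evaluation in Paley-Wiener spaces]{On the extremal function and the monotonicity conjecture for point evaluation in Paley-Wiener spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\cC_p$ be the best constant in the inequality $|f(0)|^p\leq \cC_p\|f\|_p^p$ for entire functions of exponential type at most $\pi$. We prove the conjecture of Brevig, Chirre, Ortega-Cerd\`a and Seip that $\cC_p/p$ is strictly decreasing on $(0,\infty)$, and its analogue in $\RR^d$, with or without a Dunkl weight. For every $p>0$ we show that the extremal function is unique, and we express this function and the best constant through a conformal map onto an explicit domain. We also obtain the bound $np/2+1$, $p\geq2$, conjectured by Instanes for polynomials of degree $n$ on the circle.
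\end{abstract}

\maketitle

\section{Introduction}

Nikolskii's inequality $\|f\|_\infty^p\leq\cC_p\|f\|_p^p$ bounds an entire function of exponential type at most $\pi$ by its $L^p$ norm on the real line. The best constant $\cC_p$ and its counterparts in $\RR^d$ govern the asymptotics of $L^p$ Christoffel functions and of Nikolskii constants on spheres \cite{DGT,LL}, and they have applications in analytic number theory; see the survey \cite{Go}. Plancherel's theorem gives $\cC_2=1$, and taking powers of $f$ gives $\cC_{mp}\leq m\cC_p$ for positive integers $m$. H\"ormander and Bernhardsson \cite{HB} computed $\cC_1=0.5409288\ldots$, and the corresponding extremal function was characterized by Bondarenko, Ortega-Cerd\`a, Radchenko and Seip \cite{BORS}. The whole range of exponents was studied by Brevig, Chirre, Ortega-Cerd\`a and Seip \cite{BCOS}, who posed the following \emph{monotonicity conjecture}:
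$$
\text{the function } p\mapsto \cC_p/p \text{ is strictly decreasing on } (0,\infty).
$$
In its support they proved that $\cC_p<p/2$ for $p>2$, verified numerically that $\cC_p>p/2$ for $1\leq p<2$, and estimated $\cC_p$ as $p\to0$ and $p\to\infty$. They also showed that extremal functions exist and have only real zeros. Uniqueness of the extremal function was known for $p\geq1$. In the present paper we prove the conjecture.

We work with the weight $|x|^{N-1}$, where $N\geq1$ is real, and denote the best constant for evaluation at the origin by $\cC_{p,N}$, so that $\cC_p=\cC_{p,1}$. Theorem~\ref{thm:Extremal} shows that the extremal function is unique for all $p>0$. It expresses this function and $\cC_{p,N}$ through the conformal map of the half-plane onto an explicit comb-like domain. The main result, Theorem~\ref{thm:Monotone}, states that $\cC_{p,N}/p^N$ is strictly decreasing in $p$. As applications we obtain the same conclusions in $\RR^d$, see Theorem~\ref{thm:Rd}, and we replace the factor $\lceil p/2\rceil^d$ in the classical multidimensional Nikolskii inequality \cite{NW} by $(p/2)^d$ for $p>2$, see Corollary~\ref{cor:Rd}. In Theorem~\ref{thm:Circle} we prove the conjecture of Instanes \cite{In} that the Nikolskii constant for polynomials of degree $n$ on the circle is at most $np/2+1$ for $p\geq2$. This was shown in \cite{In} when $n\leq4$ or $p\geq6.8$.

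The plan of the proof has a parallel in the work of Graczyk, Luks and R\"osler \cite{GLR} on the Dunkl Laplacian. They subtract from the Newton kernel its mirror image in the sphere and obtain a positive Green function. Its normal derivative is the Poisson kernel, and a Poisson-Jensen formula turns it into identities for $L^p$ norms. We subtract from a harmonic measure its mirror image in an axis of one tooth of the comb. The difference has a sign, and its normal derivative shows that a certain potential, which takes the place of the Green function, is positive at the zeros of the extremal function. A Poisson-Jensen inequality then gives the sign of the derivative in $p$. As in \cite{GLR}, a Dunkl weight enters through the number $N=d+2\gamma$. Several ingredients of the proof are borrowed. The orthogonality relations for extremal functions come from \cite{BCOS,HB}. Comparison with a mirror image is the basic step of polarization \cite{Du}. First order equations for Cauchy transforms of weights go back to Laguerre, and maps onto combs with straight teeth are a classical tool for extremal problems in the uniform norm \cite{EY}.

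Section 2 fixes the notation and contains the variational properties of extremal functions. The conformal map is constructed in Section 3. Section 4 is devoted to the reflection argument, the Poisson-Jensen inequality and the monotonicity conjecture. Section 5 treats $\RR^d$ and the circle.

\section{Preliminaries}

Throughout, $0<p<\infty$ and $N\geq1$. We write $z=x+iy$ and $\HH=\{y>0\}$. Let $\cE$ be the class of entire functions of exponential type at most $\pi$. We put
\begin{equation}\label{Problem}
I_p(f):=\int_\RR|f(x)|^p|x|^{N-1}dx,\qquad \frac1{\cC_{p,N}}:=\inf\{I_p(f): f\in\cE,\ f(0)=1\}.
\end{equation}
The infimum is finite, as one sees from a high power of a dilate of $\sin z/z$. A minimizer is called \emph{extremal}. The letter $C$ stands for a positive constant which may change from line to line. We need four classical facts.

(A) If $f\in\cE\cap L^p(\RR)$, then $\int|f(x+iy)|^pdx\leq e^{p\pi|y|}\|f\|_p^p$, the function $f$ is bounded on $\RR$, and $|f(z)|\leq\|f\|_\infty e^{\pi|y|}$, see \cite[Chapter 6]{Bo}. If in addition $f$ is real on $\RR$, has type exactly $\pi$ and has only real zeros, then the number of zeros in each of the intervals $[0,r]$ and $[-r,0]$ is asymptotic to $r$ as $r\to\infty$ (the Cartwright-Levinson theorem, \cite[Lecture 17]{Le}).

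(B) If $g:\HH\to\HH$ is holomorphic, then $|g(z)|$ and $1/|g(z)|$ are at most $C(1+|z|^2)/y$. Moreover, $g(z)/z$ has a limit $b\geq0$ as $z\to\infty$ nontangentially, and $\im g(z)\geq by$. This follows from the Herglotz representation.

(C) Let $\rho\in L^1(\RR)$ be real and H\"older continuous of order $\alpha\in(0,1)$ near $x_0$. Then $\int\rho(s)(s-z)^{-1}ds$ extends from $\HH$ to a function which is H\"older continuous of order $\alpha$ near $x_0$ in $\overline\HH$, and its derivative is $O(y^{\alpha-1})$ there. Its value at a real point $x$ is the principal value of the integral plus $i\pi\rho(x)$ (Plemelj-Privalov). It continues analytically across every interval on which $\rho$ is real analytic.

(D) Let $v$ be subharmonic and bounded above in a subdomain of a half-plane. If $\limsup v\leq0$ at all but countably many finite boundary points, then $v\leq0$, see \cite[Theorem 3.6.9]{Ra}.

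\smallskip

Let $f\in\cE$ and $I_p(f)<\infty$. By (A) and the mean value inequality for $|f|^p$ on discs of radius one,
$$
\|f\|_\infty^p\leq e^{p\pi}\|f\|_p^p\leq e^{p\pi}\left(2r\|f\|_\infty^p+r^{1-N}I_p(f)\right),\quad r>0.
$$
The choice $r=e^{-p\pi}/4$ gives
\begin{equation}\label{Rough}
\|f\|_\infty^p\leq(4e^{p\pi})^NI_p(f).
\end{equation}
For $N=1$, most of the next two lemmas is contained in \cite{BCOS}. We give proofs which cover all $p$ and $N$.

\begin{lem}\label{lem:Basic}
\begin{enumerate}
\item[(i)] Extremal functions exist, and $p\mapsto1/\cC_{p,N}$ is lower semicontinuous.
\item[(ii)] An extremal function $f$ is real on $\RR$, has type exactly $\pi$, and has only real zeros. The branch of $\log f$ in $\HH$ which vanishes at $0$ satisfies
\begin{equation}\label{LogAsymp}
\log f(z)=-i\pi z+o(|z|)\quad\text{as $z\to\infty$ nontangentially.}
\end{equation}
\end{enumerate}
\end{lem}

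\begin{proof}
Suppose that $p_j\to p$, $f_j\in\cE$, $f_j(0)=1$, and that $I_{p_j}(f_j)$ is bounded. By \eqref{Rough} we have $|f_j(z)|\leq Ce^{\pi|y|}$, so a subsequence converges locally uniformly to an element of $\cE$. Both claims in (i) now follow from Fatou's lemma.

Let $f$ be extremal. If its type were at most $\sigma\in(0,\pi)$, then $f(\pi z/\sigma)$ would be a better competitor. If $a$ were a nonreal zero, then replacing the factor $1-z/a$ by $1-z\re(1/a)$ would decrease $I_p(f)$. Hadamard's factorization therefore gives $f(z)=e^{icz}f_1(z)$ with $c\in\RR$ and $f_1$ real on $\RR$. As $|f_1(\bar z)|=|f_1(z)|$, we get $|f_1(z)|\leq Ce^{(\pi-|c|)|y|}$. But $f_1$ is extremal too, hence $c=0$. Finally, apply (B) to $g=-i\log(e^{i\pi z}f(z)/K)$ with $K>\|f\|_\infty$. It gives $|f(z)|\leq Ke^{(\pi-b)|y|}$. Thus $b=0$, which is \eqref{LogAsymp}.
\end{proof}

With an extremal function $f$ we associate the probability density
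$$
\rho(x):=\cC_{p,N}|f(x)|^p|x|^{N-1}.
$$
It is locally H\"older continuous, and it is real analytic away from $0$ and the zeros of $f$.

\begin{lem}\label{lem:Zeros}
Every zero $t$ of an extremal function is simple and satisfies
\begin{equation}\label{Orth}
\int_\RR\frac{x}{x-t}\,\rho(x)dx=0.
\end{equation}
\end{lem}

\begin{proof}
For real $\varepsilon$ the function $f_\varepsilon(z)=f(z)((1+\varepsilon)z-t)/(z-t)$ competes in \eqref{Problem}. For small $\varepsilon$ we have $I_p(f_\varepsilon)=(1+\varepsilon)^pJ(t/(1+\varepsilon))$, where
$$
J(s)=\int_\RR|x-s|^p\left|\frac{f(x)}{x-t}\right|^p|x|^{N-1}dx.
$$
Since $|x|^{p-1}$ is locally integrable, $J$ is of class $C^1$ and may be differentiated under the integral sign. The vanishing of the derivative at $\varepsilon=0$ is \eqref{Orth}.

Suppose that $t$ is a multiple zero, and let $Y(x)=x^2/(x-t)^2$. Then $(1-\varepsilon Y)f$ competes in \eqref{Problem}, so
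\begin{equation}\label{Split}
\int_\RR\left(|1-\varepsilon Y|^p-1\right)\rho\,dx\geq0,\quad\varepsilon>0.
\end{equation}
If $p\geq1$, we divide by $\varepsilon$ and let $\varepsilon\to0$. By convexity and monotone convergence we get $-p\int Y\rho\geq0$, which is false. If $p<1$, choose $a$ with $(1+p)/2<a<\min(1,p+1/2)$. Then $\int Y^a\rho<\infty$. The following integral converges absolutely, and splitting it at $1$ into two beta integrals gives
$$
\int_0^\infty\left(|1-\varepsilon|^p-1\right)\frac{d\varepsilon}{\varepsilon^{a+1}}=\frac{\Gamma(p+1)\Gamma(a-p)}{\Gamma(a+1)}\left(1-\frac{\sin\pi(a-p)}{\sin\pi a}\right).
$$
This number is negative, because $1/2<a-p/2<1$. By Fubini's theorem, the integral of the left-hand side of \eqref{Split} against $\varepsilon^{-a-1}d\varepsilon$ equals this number times $\int Y^a\rho$, a contradiction.
\end{proof}

We number the zeros as $\dots<t_{-2}<t_{-1}<0<t_1<t_2<\dots$ and put $t_0=0$. By (A), $t_n/n\to1$ as $|n|\to\infty$. With $\lambda:=f'/f$, Hadamard's factorization and \eqref{LogAsymp} give
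\begin{equation}\label{Lambda}
\im\lambda(z)=-\sum_{n\neq0}\frac{y}{|z-t_n|^2},\qquad \lim_{y\to\infty}\lambda(iy)=-i\pi.
\end{equation}

\section{The extremal function}

Let
$$
\eta_n:=\pi\left(\frac{N+1}2+np\right),\quad n=0,1,2,\dots,
$$
and let $\delta(\eta)$ be the distance from $\eta\in\RR$ to the set $\{\pm\eta_n:n\geq0\}$. We define
$$
\Omega=\Omega_{p,N}:=\left\{\xi+i\eta:\ e^\xi>\cos\left(\delta(\eta)\wedge\frac\pi2\right)\right\}.
$$
In other words, $\Omega$ is the plane with the translates by $\pm i\eta_n$ of the tooth $\{|\eta|<\pi/2,\ \xi\leq\log\cos\eta\}$ removed. The teeth overlap when $p<1$. The set $\Omega$ is a domain, and it contains the real axis and the half-plane $\{\xi>0\}$.

\begin{thm}\label{thm:Extremal}
For all $0<p<\infty$ and $N\geq1$ there is exactly one extremal function $f$. It is even, and its zeros are real and simple. There is exactly one conformal map $w$ of $\HH$ onto $\Omega_{p,N}$ which takes the positive imaginary axis onto $\RR$ and satisfies $w(iy)\sim\pi py$ as $y\to\infty$. In terms of this map,
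\begin{equation}\label{Formula}
\cC_{p,N}=\lim_{y\to0^+}\frac{e^{w(iy)}}{\pi y^N},\qquad f(z)^p=\frac{N\,e^{w(z)}}{\pi\cC_{p,N}\,(-iz)^N\,z\,w'(z)},\quad z\in\HH.
\end{equation}
\end{thm}

The theorem will follow from the two lemmas below, in which $f$ is an arbitrary extremal function. For $z\in\HH$ let
$$
\Phi(z):=\frac1z+\int_\RR\frac{\rho(s)}{s-z}ds=\frac1z\int_\RR\frac{s\rho(s)}{s-z}ds,\qquad h(z):=\frac{z^2\Phi(z)}N.
$$
By (C), $\Phi$ is continuous on $\overline\HH\setminus\{0\}$ with $\im\Phi=\pi\rho$ on the real axis, and $\Phi(z)-1/z$ is bounded near $0$. Relation \eqref{Orth} says that $\Phi(t_n)=0$ for $n\neq0$. Furthermore,
\begin{equation}\label{ImH}
N\im h(z)=\int_\RR\frac{y}{|s-z|^2}\,s^2\rho(s)ds>0.
\end{equation}

\begin{lem}\label{lem:ODE}
In $\HH$ we have
\begin{equation}\label{ODE}
\frac{h'(z)}{h(z)}+\frac1{h(z)}=p\lambda(z)+\frac{N+1}z.
\end{equation}
\end{lem}

\begin{proof}
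The claim is equivalent to the vanishing of
$$
S(z):=\Phi'(z)-\left(p\lambda(z)+\frac{N-1}z\right)\Phi(z)+\frac N{z^2}.
$$
On each interval $(t_n,t_{n+1})$ we have $\im S=\pi(\rho'-(p\lambda+(N-1)/x)\rho)=0$. By Schwarz reflection, $S$ extends holomorphically to $\CC\setminus\{t_n:n\in\ZZ\}$. Since $\Phi(t_n)=0$ for $n\neq0$, (C) gives $S=O(|y|^{\alpha-1})$ near these points, for some $\alpha\in(0,1)$. Near $0$ the terms of order $z^{-2}$ cancel, and $S=O(|z|^{-1}+|y|^{\alpha-1})$. Hence the integrals of $|zS(z)|$ over small circles around any $t_n$ tend to zero with the radius. It follows that $zS(z)$ is entire.

We have $|\Phi|\leq2/y$ and $|\Phi'|\leq2/y^2$ in $\HH$, and (B) applies to $-\lambda$. Therefore $|zS(z)|\leq C(1+|z|)^3/y^2$. Averaging $\log|zS(z)|$ over discs of radius one shows that $zS(z)$ has polynomial growth, so it is a polynomial. As $z=iy\to i\infty$, we have $z\Phi(z)\to0$ by dominated convergence and $z\Phi'(z)\to0$, while $\lambda(z)$ is bounded. Thus the polynomial is zero.
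\end{proof}

Taking the arguments of $z$ and $h(z)$ in $(0,\pi)$, we now define
\begin{equation}\label{DefW}
w(z):=p\log f(z)+(N+1)\log z-\log h(z)+\log\frac{\pi\cC_{p,N}}N-\frac{i\pi N}2.
\end{equation}
By Lemma~\ref{lem:ODE}, $w'=1/h$. From \eqref{LogAsymp} and (B), and from $h(z)\sim z/N$ at the origin, we get
\begin{align}
w(z)&\sim-i\pi pz&&\text{as $z\to\infty$ nontangentially,}\label{WInf}\\
w(z)&=N\log(-iz)+\log(\pi\cC_{p,N})+o(1)&&\text{as $z\to0$.}\label{WZero}
\end{align}
We write $\psi_p:=\frac\pi2(p\wedge1)$ and
$$
\zeta_n(\psi):=\log\cos\psi-i\psi-i\eta_n,\qquad\Gamma_n:=\{\zeta_n(\psi):|\psi|<\psi_p\},\quad n\geq1.
$$

\begin{lem}\label{lem:Map}
The function $w$ maps $\HH$ conformally onto $\Omega$. For $n\geq1$ it extends analytically across $(t_n,t_{n+1})$ and maps this interval onto $\Gamma_n$. There $w(x)=\zeta_n(\psi(x))$, where
\begin{equation}\label{Psi}
h(x)=i|h(x)|e^{i\psi(x)},\qquad\psi'(x)=\frac{\cos\psi(x)}{|h(x)|}.
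\end{equation}
\end{lem}

\begin{proof}
Since $\im w'<0$ in the convex set $\HH$, integration along segments shows that $w$ is injective. We determine its boundary values.

On each interval $(t_n,t_{n+1})$, $n\in\ZZ$, the function $h$ is analytic and
$$
\im h(x)=\frac{\pi\cC_{p,N}}N|f(x)|^p|x|^{N+1}>0.
$$
Define $\psi(x)\in(-\pi/2,\pi/2)$ by the first formula in \eqref{Psi}. The argument of $f$ drops by $\pi$ at each zero. Hence \eqref{DefW} gives, for $n\geq0$,
\begin{equation}\label{Bdry}
w(x)=\log\cos\psi(x)-i\psi(x)+\begin{cases}-i\eta_n,&t_n<x<t_{n+1},\\ \phantom{-}i\eta_n,&t_{-n-1}<x<t_{-n}.\end{cases}
\end{equation}
The imaginary part of $w'=1/h$ yields the second formula in \eqref{Psi}, that is, $(\tan\psi)'=1/\im h$. So $\psi$ increases on each interval. As $1/\im h$ is not integrable at $0$, we have $\psi(0\pm)=\mp\pi/2$.

Let $t$ be a zero of $f$. The derivative of $e^{-w}$ is a nonzero multiple of $f^{-p}z^{-N-1}$. Near $t$ it is therefore $(z-t)^{-p}$ times a nonvanishing analytic function. If $p\geq1$, then $\re w(z)\to-\infty$ as $z\to t$, and $\psi(t\pm)=\mp\pi/2$. If $p<1$, then $e^{-w}$ is continuous at $t$, with $|e^{-w(t)}|\geq1$ by \eqref{Bdry}, so $w$ is continuous at $t$. Comparing the one-sided limits in \eqref{Bdry}, we find that $\cos\psi(t-)=\cos\psi(t+)$ and $\psi(t-)-\psi(t+)=\pi p$. In both cases
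$$
\psi(t\pm)=\mp\psi_p.
$$
Together with \eqref{WZero} this shows that $w$ has a limit in $\CC\cup\{\infty\}$ at every real point, and that the finite limits form exactly the set $\partial\Omega$.

Next we check that $w(z)\to\infty$ as $z\to\infty$ in $\HH$. For $|x|\leq y$ this is \eqref{WInf}. Let $x>y$; the case $x<-y$ is symmetric. We have $\im w=p\arg f+O(1)$, and $\arg f$ decreases in $x$ by \eqref{Lambda}. If $y\to\infty$, then $\arg f(z)\leq\arg f(y+iy)\to-\infty$ by \eqref{LogAsymp}. If $y\leq y_0$ and $x\to\infty$, then integration of \eqref{Lambda} gives
$$
\arg f(z)\leq\arg f(iy)-\frac\pi4\,\#\{n:y_0\leq t_n\leq x\}\to-\infty.
$$
Consequently the boundary of $w(\HH)$ in $\CC$ is $\partial\Omega$, and $w(\HH)$ is a component of $\CC\setminus\partial\Omega$. By \eqref{WInf} it meets $\{\xi>0\}$, so it equals $\Omega$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Extremal}]
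Let $w_1,w_2$ be the maps \eqref{DefW} for two extremal functions. By Lemma~\ref{lem:Map}, $w_1=w_2\circ\tau$ with an automorphism $\tau$ of $\HH$. As $\re w_2$ is bounded above on bounded sets and $\re w_1(iy)\to\infty$, the map $\tau$ fixes $\infty$. By \eqref{WInf}, $\tau(z)=z+b$ with $b\in\RR$. Now $\im w_1(iy)\to0$ as $y\to0$ by \eqref{WZero}. On the other hand, \eqref{DefW} and the monotonicity of $\arg f$ in $x$ give $\liminf|\im w_2|\geq\pi N/2$ at every real point other than $0$. Hence $b=0$ and $w_1=w_2$.

The formulas \eqref{Formula} follow from \eqref{WZero}, \eqref{DefW} and $w'=1/h$. The second of them shows that the two extremal functions coincide. Since $f(-z)$ is extremal, $f$ is even. Then $f(iy)>0$ and $h(iy)\in i\RR$, so $w(iy)$ is real. It increases from $-\infty$ to $\infty$ and satisfies $w(iy)\sim\pi py$. Any conformal map with the properties stated in the theorem differs from $w$ by a dilation of $\HH$, and the normalization at infinity makes this dilation trivial.
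\end{proof}

\section{Poisson-Jensen inequality and the monotonicity\\ conjecture}

In this section $f$ is the extremal function, so $\rho$ is even and $f(z)=\prod_{n\geq1}(1-z^2/t_n^2)$. We first record the behaviour of $m(x):=x^2\rho(x)$ at infinity.

\begin{lem}\label{lem:Tail}
\begin{enumerate}
\item[(i)] $\int_{-R}^Rm(x)dx\leq CR$ for $R\geq1$.
\item[(ii)] As $R\to\infty$, the measures $m(Rs)ds$ converge vaguely to $\frac N{\pi^2p}ds$.
\item[(iii)] $I_q(f)<\infty$ for all $q>pN/(N+1)$.
\end{enumerate}
\end{lem}

\begin{proof}
By \eqref{WInf} and Cauchy's estimates, $h=1/w'\to i/(\pi p)$ nontangentially at infinity. Formula \eqref{ImH} with $z=iR$ gives (i). It also shows that the Poisson integrals of $m(Rs)ds$ converge to $N/(\pi^2p)$ at every point of $\HH$. This implies (ii), by the uniqueness of the Herglotz representation. For $q<p$ and $R\geq1$, H\"older's inequality and (i) yield
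$$
\int_{R\leq|x|\leq2R}|f(x)|^q|x|^{N-1}dx\leq CR^{N(1-q/p)-q/p}.
$$
Summing over dyadic $R$ we get (iii) for $q<p$. For $q\geq p$ it holds because $f$ is bounded.
\end{proof}

We introduce the potential
$$
U(z):=\int_\RR\log\left|1-\frac sz\right|\rho(s)ds,\quad z\neq0.
$$
If $\rho$ were the harmonic measure at $0$ of a domain, $U$ would be its Green function with pole at $0$, and positivity would be automatic. We shall prove that our $U$ is positive at the zeros of $f$. The proof rests on a comparison of the quantities
$$
\kappa_n(\psi):=\frac{|h(x)|}x,\quad\text{where } x\in(t_n,t_{n+1})\text{ and } w(x)=\zeta_n(\psi).
$$

\begin{lem}\label{lem:Reflection}
For all $n\geq1$ we have
\begin{align}
\kappa_n(-\psi)&>\kappa_n(\psi),&0<\psi&<\psi_p,\label{Refl1}\\
\kappa_n(-\psi)&>\kappa_{n+1}(\psi),&|\psi|&<\psi_p.\label{Refl2}
\end{align}
\end{lem}

\begin{proof}
The map $w$ takes the first quadrant onto $\Omega_-:=\Omega\cap\{\eta<0\}$. The function $\vartheta:=\arg w^{-1}$ is harmonic in $\Omega_-$, and $0<\vartheta<\pi/2$. Its boundary values are $\pi/2$ on the real axis and $0$ on $\partial\Omega\cap\{\eta<0\}$. It extends harmonically across each $\Gamma_n$, and its inner normal derivative at $\zeta_n(\psi)=w(x)$ is
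$$
|\nabla\vartheta|=\frac1{x|w'(x)|}=\kappa_n(\psi).
$$

Fix an integer $j\geq1$ and put $a=\eta_0+j\pi p/2$. Let $\zeta^*$ be the mirror image of $\zeta$ in the line $\{\eta=-a\}$, and let
$$
D:=\Omega\cap\{-2a<\eta<-a\}.
$$
The progression $\Lambda=-\eta_0+\pi p\ZZ$ is symmetric about $-a$. We have $\delta(\eta)\geq\dist(\eta,\Lambda)$ for all $\eta<0$, with equality for $\eta\leq-\eta_0$. Therefore $\zeta^*\in\Omega_-$ whenever $\zeta\in D$, and
$$
v(\zeta):=\vartheta(\zeta^*)-\vartheta(\zeta)
$$
is a bounded harmonic function in the domain $D$. At the points of $\partial D\cap\partial\Omega$ we have $\liminf v\geq0$, because $\vartheta(\zeta)\to0$. On $\Omega\cap\{\eta=-a\}$ we have $v=0$. On $\Omega\cap\{\eta=-2a\}$ we have $v=\pi/2-\vartheta>0$. By (D) and the strong maximum principle, $v>0$ in $D$.

Suppose now that $\zeta$ lies below the line $\{\eta=-a\}$, and that both $\zeta$ and $\zeta^*$ lie on arcs $\Gamma_l$ with $l\geq1$. Then $v$ vanishes on $\partial D$ near $\zeta$, and Hopf's lemma gives $|\nabla\vartheta(\zeta^*)|>|\nabla\vartheta(\zeta)|$. For $j=2n$ and $\zeta=\zeta_n(\psi)$, $\psi>0$, this is \eqref{Refl1}. For $j=2n+1$ and $\zeta=\zeta_{n+1}(\psi)$ it is \eqref{Refl2}.
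\end{proof}

\begin{prop}\label{prop:Positive}
For all $n\geq1$ we have $U(t_n)>U(t_{n+1})>0$.
\end{prop}

\begin{proof}
In $\HH$ we have $\partial_xU=-\re\Phi$, and both $U$ and $\Phi$ are continuous on $\overline\HH\setminus\{0\}$. On $(t_n,t_{n+1})$, \eqref{Psi} gives $\re\Phi=-Nx^{-2}|h|\sin\psi$ and $dx=|h|d\psi/\cos\psi$. Hence
\begin{align*}
U(t_n)-U(t_{n+1})&=\int_{t_n}^{t_{n+1}}\re\Phi(x)dx=-N\int_{-\psi_p}^{\psi_p}\kappa_n(\psi)^2\tan\psi\,d\psi\\
&=N\int_0^{\psi_p}\left(\kappa_n(-\psi)^2-\kappa_n(\psi)^2\right)\tan\psi\,d\psi.
\end{align*}
The integrals converge absolutely, since $\Phi$ is bounded on $[t_n,t_{n+1}]$. The last one is positive by \eqref{Refl1}.

It remains to show that $\liminf_{t\to\infty}U(t)\geq0$. The function $\log|1-s/t|$ is negative only for $0<s<2t$. The contribution of $0<s\leq t/2$ to $U(t)$ tends to $0$ by dominated convergence. On $(t/2,2t)$ we have $\rho\leq Ct^{N-1}$ and, by Lemma~\ref{lem:Tail}(i), $\int_{t/2}^{2t}\rho\leq C/t$. We use the first bound for $|s-t|<t^{-N}$ and the second one elsewhere. This shows that the contribution of $(t/2,2t)$ is $O(t^{-1}\log t)$.
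\end{proof}

\noindent The next result is a Poisson-Jensen inequality for the subharmonic function $\log|f|^p$. The term $N$ in it is the contribution of the point at infinity.

\begin{prop}\label{prop:Jensen}
The function $u:=\log|f|^p$ belongs to $L^1(\rho\,dx)$, and
$$
N+\int_\RR u\rho\,dx\geq2p\sum_{n\geq1}U(t_n).
$$
\end{prop}

\begin{proof}
Integrability follows from Lemma~\ref{lem:Tail}(iii). Let
$$
u_R(z):=p\sum_{0<t_n\leq R}\log\left|1-\frac{z^2}{t_n^2}\right|,\quad\text{so that}\quad\int_\RR u_R\rho\,dx=2p\sum_{0<t_n\leq R}U(t_n).
$$
We have to show that $\limsup_{R\to\infty}\int u_R\rho\leq N+\int u\rho$. Fix $0<\varepsilon<1/2$.

For $|x|\leq\varepsilon R$ we have $u_R(x)-u(x)\leq2px^2\sum_{t_n>R}t_n^{-2}\leq Cx^2/R$. By Lemma~\ref{lem:Tail}(i),
\begin{equation}\label{Inner}
\limsup_{R\to\infty}\int_{|x|\leq\varepsilon R}u_R\rho\,dx\leq\int_\RR u\rho\,dx+C\varepsilon,
\end{equation}
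with $C$ independent of $\varepsilon$. Next, $u_R(x+iy)$ increases with $y\geq0$. So for any $b>0$,
\begin{equation}\label{Outer}
\int_{|x|>\varepsilon R}u_R\rho\,dx\leq\int_{|s|>\varepsilon}\frac{u_R(R(s+ib))}{R}\,\frac{m(Rs)}{s^2}\,ds.
\end{equation}
Since $t_n/n\to1$, we have
$$
\frac{u_R(R(s+ib))}R\to p\,g(s+ib),\qquad g(z):=\int_0^1\log\left|1-\frac{z^2}{r^2}\right|dr,
$$
locally uniformly in $s\in\RR$. The left-hand side is $O(\log(2+|s|))$ uniformly for large $R$. By Lemma~\ref{lem:Tail}(i) and a dyadic decomposition, the part $|s|>K\geq2$ of the integral on the right of \eqref{Outer} is $O(K^{-1}\log K)$, uniformly for large $R$. By Lemma~\ref{lem:Tail}(ii), this integral therefore converges to
$$
\frac N{\pi^2}\int_{|s|>\varepsilon}\frac{g(s+ib)}{s^2}ds.
$$
We add \eqref{Inner}, let $b\to0$ by monotone convergence, and then let $\varepsilon\to0$. For real $s$ we have $g(s)=(1+s)\log|1+s|+(1-s)\log|1-s|$, and integration by parts gives
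$$
\int_\RR\frac{g(s)}{s^2}ds=\int_\RR\log\left|\frac{1+s}{1-s}\right|\frac{ds}s=\pi^2.
$$
This completes the proof.
\end{proof}

\noindent We can now establish the main result. The case $N=1$ is the monotonicity conjecture.

\begin{thm}\label{thm:Monotone}
For every $N\geq1$ the function $p\mapsto\cC_{p,N}/p^N$ is strictly decreasing on $(0,\infty)$.
\end{thm}

\begin{proof}
Put $H(q)=q^N/\cC_{q,N}$. Fix $p$, let $f$ be extremal for $p$, and let $\phi(q)=q^NI_q(f)$. Then $H\leq\phi$ and $H(p)=\phi(p)$. By Lemma~\ref{lem:Tail}(iii), $\phi$ is finite and differentiable near $p$. Propositions \ref{prop:Positive} and \ref{prop:Jensen} give
$$
\frac{\phi'(p)}{\phi(p)}=\frac1p\left(N+\int_\RR u\rho\,dx\right)\geq2\sum_{n\geq1}U(t_n)>0.
$$
Thus $H(q)<H(p)$ for all $q<p$ sufficiently close to $p$. Now let $0<p_1<p_2$. By Lemma~\ref{lem:Basic}(i), $H$ attains its minimum on $[p_1,p_2]$. We have just seen that no point of $(p_1,p_2]$ is a minimum point. Hence $H(p_1)<H(p_2)$.
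\end{proof}

\noindent Comparison with the exponents $1$ and $2$ gives explicit bounds.

\begin{cor}
We have $\cC_p>p/2$ for $0<p<2$, and $\cC_p<p\,\cC_1$ for $p>1$.
\end{cor}

\noindent The second inequality of Lemma~\ref{lem:Reflection} shows that the zeros are uniformly separated for every $p>0$.

\begin{cor}
The sequence $(t_{n+1}/t_n)_{n\geq1}$ is strictly decreasing, and $t_{n+1}-t_n\to1$.
\end{cor}

\begin{proof}
By \eqref{Psi}, $\ell_n:=\log(t_{n+1}/t_n)=\int_{-\psi_p}^{\psi_p}\kappa_n(\psi)d\psi/\cos\psi$. So $\ell_n>\ell_{n+1}$ by \eqref{Refl2}. Since $t_n/n\to1$, for each $c>1$ the sums of $\ell_j$ over $n\leq j<cn$ and over $n/c\leq j<n$ both tend to $\log c$. By monotonicity,
$$
\frac{\log c}{c-1}\leq\liminf_{n\to\infty} n\ell_n\leq\limsup_{n\to\infty} n\ell_n\leq\frac{c\log c}{c-1}.
$$
Letting $c\to1$ we get $n\ell_n\to1$, and therefore $t_{n+1}-t_n=t_n(e^{\ell_n}-1)\to1$.
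\end{proof}

\section{Nikolskii inequalities in $\RR^d$ and on the circle}

Let $\BB$ and $\s$ be the unit ball and the unit sphere of $\RR^d$, and let $\sigma$ be the surface measure. For a root system with positive roots $R_+$ and a multiplicity function $k\geq0$, put
$$
\omega_k(x)=\prod_{\alpha\in R_+}|\langle\alpha,x\rangle|^{2k(\alpha)},\qquad\gamma=\sum_{\alpha\in R_+}k(\alpha),\qquad d_k=\int_\s\omega_k\,d\sigma.
$$
The unweighted case is $k=0$. Let $\cE_d$ be the class of entire functions $F$ on $\CC^d$ such that $|F(z)|\leq C_\varepsilon e^{(\pi+\varepsilon)|z|}$ for every $\varepsilon>0$. Reductions of the corresponding extremal problem to one variable are well known, see \cite{Go} and the references there. Since Theorem~\ref{thm:Extremal} provides an even minimizer, the reduction works for all $p>0$.

\begin{thm}\label{thm:Rd}
Let $0<p<\infty$ and $N=d+2\gamma$. For all $F\in\cE_d$ we have
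\begin{equation}\label{Rd}
|F(0)|^p\leq\frac{2\,\cC_{p,N}}{d_k}\int_{\RR^d}|F(x)|^p\omega_k(x)dx.
\end{equation}
Equality holds exactly for the multiples of $f(|x|)$, where $f$ is given by \eqref{Formula}. In particular, the best constant divided by $p^{d+2\gamma}$ is strictly decreasing in $p$.
\end{thm}

\begin{proof}
In polar coordinates,
$$
\int_{\RR^d}|F|^p\omega_k\,dx=\frac12\int_\s I_p(F_\theta)\,\omega_k(\theta)d\sigma(\theta),\qquad F_\theta(z):=F(z\theta).
$$
Each $F_\theta$ belongs to $\cE$, which proves \eqref{Rd}. Since $f$ is even, $f(|x|)$ extends to an element of $\cE_d$, and it gives equality. Conversely, equality with $F(0)=1$ forces $F_\theta=f$ for almost every $\theta$, by Theorem~\ref{thm:Extremal}, and equality with $F(0)=0$ forces $F=0$. The last claim is Theorem~\ref{thm:Monotone}.
\end{proof}

For $k=0$ the inequality is invariant under translations. When $p=2$, its best constant is $2^{-d}|\BB|$, by the Paley-Wiener and Plancherel theorems. This leads to the following estimate.

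\begin{cor}\label{cor:Rd}
The best constant in the inequality $\|F\|_\infty^p\leq C\|F\|_p^p$, $F\in\cE_d\cap L^p(\RR^d)$, is smaller than $|\BB|(p/4)^d$ for $p>2$, and larger than $|\BB|(p/4)^d$ for $0<p<2$.
\end{cor}

We finally turn to the circle. The definition \eqref{DefW} makes sense for functions with real zeros which are not extremal, and the boundary values of $w$ still lie on teeth. Here this observation suffices.

\begin{thm}\label{thm:Circle}
Let $p\geq2$. Every polynomial $P$ of degree at most $n$ satisfies
$$
\max_{|z|=1}|P(z)|^p\leq\left(\frac{np}2+1\right)\frac1{2\pi}\int_0^{2\pi}|P(e^{ix})|^pdx.
$$
\end{thm}

\begin{proof}
By rotation it is enough to estimate $|P(1)|$, and we may assume that $P(1)=1$. Then
$$
T(x):=e^{-inx/2}P(e^{ix})=\prod_{j=1}^n\left(\cos\frac x2+c_j\sin\frac x2\right)
$$
with some $c_j\in\CC$. Replacing $c_j$ by $\re c_j$ does not increase $|T|$ on $\RR$. By continuity we may therefore assume that the $c_j$ are real and distinct, so that all zeros of $T$ are real and simple. Let $1/A$ be the mean value of $|T|^p$, and let $\beta=np/2+1$. We must prove that $A\leq\beta$.

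For $z\in\HH$ define
\begin{align*}
h(z)&:=2\sin^2\frac z2\left(\cot\frac z2+\frac A{2\pi}\int_0^{2\pi}\cot\frac{s-z}2\,|T(s)|^pds\right),\\
G(z)&:=2A\sin^2\frac z2\;T(z)^p.
\end{align*}
We take the branch of $\log G$ which is real immediately to the right of $0$. The bracket is $O(e^{-y})$ as $y\to\infty$, so $h$ is bounded. By (C), $h$ is continuous on $\overline\HH$, $h(z)\sim z$ as $z\to0$, and $\im h=|G|$ on $\RR$. The function $|G(z)|e^{-\beta y}$ is bounded and subharmonic in $\HH$. Hence (D) gives
\begin{equation}\label{Major}
0<|G(z)|e^{-\beta y}\leq\im h(z),\quad z\in\HH.
\end{equation}
Put $w:=\log G-\log h-i\pi/2$, with $0<\arg h<\pi$. By \eqref{Major}, $\re w\leq\beta y$. Moreover,
\begin{equation}\label{CircleZero}
w(iy)=\log(Ay/2)+o(1)\quad\text{as } y\to0.
\end{equation}
On each interval between consecutive real zeros of $G$ we have, as in \eqref{Bdry},
\begin{equation}\label{CircleBdry}
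w=\log\cos\psi-i\psi+ic,\qquad|\psi|<\pi/2,
\end{equation}
with the constant $c=\arg G-\pi$. Let $E$ be the set of these constants. Neighbouring points of $E$ differ by $\pi p$ or by $2\pi$, hence by at least $2\pi$. The two points of $E$ closest to $0$ are $\pm\pi$.

Let $\delta_E(\eta)=\dist(\eta,E)\wedge\pi$ and
$$
V(\xi+i\eta):=\log^+\left|1-2e^{\xi+i\delta_E(\eta)}\right|.
$$
In a strip $|\eta-c|<\pi$, $c\in E$, we have $V(\zeta)=\log^+|1-2e^{\zeta-ic}|$. Outside these strips $V$ is the convex function $\log(1+2e^\xi)$. Across their edges $V$ is of class $C^1$, because $\partial_\eta V$ vanishes there from both sides. Thus $V$ is subharmonic in $\CC$. It vanishes on the curves \eqref{CircleBdry}, since $|1-2e^{i\psi}\cos\psi|=1$.

The subharmonic function $V(w(z))-\beta y$ is at most $\log(1+2e^{\beta y})-\beta y\leq\log3$ in $\HH$. It tends to $0$ at every real point which is not a zero of $G$. By (D), $V(w(z))\leq\beta y$. On the other hand, \eqref{CircleZero} and $\delta_E(0)=\pi$ give $V(w(iy))\sim Ay$ as $y\to0$. Therefore $A\leq\beta$.
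\end{proof}

\begin{remark}
\rm
For $N=1$ and $p=2$ the teeth of $\Omega$ are equally spaced, and
$$
w(z)=\log\frac{e^{-2\pi iz}-1}2.
$$
The formulas \eqref{Formula} then return $\cC_2=1$ and $f(z)=\sin(\pi z)/(\pi z)$. For general $p$ they determine $\cC_{p,N}$ as a conformal invariant of $\Omega_{p,N}$. We do not obtain an expression for it in terms of classical special functions.
\end{remark}

\begin{remark}
\rm
For $0<p<1$ the map $e^{-w}$ is of Schwarz-Christoffel type. It takes the intervals $(t_n,t_{n+1})$, $n\geq1$, to segments of equal length tangent to the unit circle. Indeed, $(\tan\psi)'=1/\im h$ shows that
$$
\int_{t_n}^{t_{n+1}}\frac{dx}{x^{N+1}|f(x)|^p}=\frac{2\pi\cC_{p,N}}N\tan\frac{\pi p}2,\quad n\geq1.
$$
Thus the best constant can be read off from the extremal function between any two consecutive positive zeros.
\end{remark}

\begin{thebibliography}{99}

\bibitem{Bo} R. P. Boas, \emph{Entire Functions}, Academic Press, New York, 1954.

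\bibitem{BORS} A. Bondarenko, J. Ortega-Cerd\`a, D. Radchenko, K. Seip, \emph{The H\"ormander-Bernhardsson extremal function}, preprint, 2025.

\bibitem{BCOS} O. F. Brevig, A. Chirre, J. Ortega-Cerd\`a, K. Seip, \emph{Point evaluation in Paley-Wiener spaces}, J. Anal. Math. 153 (2024); arXiv:2210.13922.

\bibitem{DGT} F. Dai, D. Gorbachev, S. Tikhonov, \emph{Nikolskii constants for polynomials on the unit sphere}, J. Anal. Math. 140 (2020); arXiv:1708.09837.

\bibitem{Du} V. N. Dubinin, \emph{Condenser Capacities and Symmetrization in Geometric Function Theory}, Birkh\"auser, Basel, 2014.

\bibitem{EY} A. Eremenko, P. Yuditskii, \emph{Comb functions}, Contemp. Math. 578 (2012), 99--118.

\bibitem{Go} D. V. Gorbachev, \emph{Sharp Bernstein-Nikolskii inequalities for polynomials and entire functions of exponential type}, arXiv:2609.32072.

\bibitem{GLR} P. Graczyk, T. Luks, M. R\"osler, \emph{On the Green function and Poisson integrals of the Dunkl Laplacian}, Potential Anal. 48 (2018), 337--360.

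\bibitem{HB} L. H\"ormander, B. Bernhardsson, \emph{An extension of Bohr's inequality}, in: Boundary Value Problems for Partial Differential Equations and Applications, Masson, Paris, 1993, 179--194.

\bibitem{In} S. M. Instanes, \emph{Point evaluation for polynomials on the circle}, preprint, 2025.

\bibitem{Le} B. Ya. Levin, \emph{Lectures on Entire Functions}, Amer. Math. Soc., Providence, 1996.

\bibitem{LL} E. Levin, D. S. Lubinsky, \emph{$L_p$ Christoffel functions, $L_p$ universality, and Paley-Wiener spaces}, J. Anal. Math. 125 (2015), 243--283.

\bibitem{NW} R. J. Nessel, G. Wilmes, \emph{Nikolskii-type inequalities for trigonometric polynomials and entire functions of exponential type}, J. Austral. Math. Soc. Ser. A 25 (1978), 7--18.

\bibitem{Ra} T. Ransford, \emph{Potential Theory in the Complex Plane}, Cambridge University Press, 1995.

\end{thebibliography}

\end{document}
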